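# Every gauge orbit has infinitely many Gribov copies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G\neq\{1\}$ be a compact simply connected Lie group. We prove that every smooth $G$-connection on a closed Riemannian 3-manifold is gauge equivalent to infinitely many smooth connections in Coulomb gauge. For large $\Lambda$, at least $c\Lambda^{3/2}$ of them have squared $L^2$ norm at most $\Lambda$. In particular, every closed 3-manifold admits infinitely many geometrically distinct harmonic maps to $S^3$. In dimension $n\ge4$ the same holds with exponent $n/2$ and singular sets of codimension four. These singularities cannot be avoided: there are open sets of smooth connections on the ball and on $\mathbb R^n$ that have no smooth Coulomb gauge satisfying the natural boundary or decay condition.

## 1. Introduction

Throughout, $G\subset U(N)$ is a nontrivial compact, connected, simply connected Lie group with Lie algebra $\mathfrak g$. The manifold $M$ is closed, connected and Riemannian, of dimension $n\ge3$. We work on the bundle $M\times G$, which for $n=3$ is the only $G$-bundle.

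Fix a smooth background connection $A_0$, and write $A^g=g^{-1}Ag+g^{-1}dg$. The Coulomb condition is
$$d_{A_0}^*(A^g-A_0)=0. \tag{1}$$
For $A_0=0$ this is the usual Coulomb or Landau gauge.

Gauge fixing originally rested on the hope that (1) has exactly one solution for each $A$. This is Conjecture 1 in Gryc's thesis [Gry]. Gribov [Gri] found orbits with several solutions. Singer [Si] and Narasimhan–Ramadas [NR] showed that no continuous gauge fixing exists over spheres. In [NR] and [Gry] the size of the ambiguity is measured indirectly, by proving that the Coulomb connection has dense holonomy over $S^3$ and over domains in $\mathbb R^3$. We address the direct question: *how many times does a given orbit meet the slice (1)?*

### Previous results

- Dell'Antonio and Zwanziger [DZ] proved that the $L^2$ norm attains its minimum on each orbit of $H^1$ gauge transformations. This gives one weak solution.
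- Uhlenbeck [U] constructed regular solutions on balls when the curvature is small. For $SU(2)$ in dimension four, Wang [W] constructed one global, possibly singular, solution with a sharp estimate, answering a question of Petrache and Rivière.
- Further copies have been constructed or counted for special connections [Gri, vB, Ho]. To my knowledge, no result gives infinitely many on an arbitrary orbit.
- For $A=A_0=0$, equation (1) says that $g:M\to G$ is harmonic. Infinite families are known for symmetric domains, for example in [CW]. For arbitrary $M$, Karpukhin and Stern [KS] proved that one nonconstant harmonic map exists, for a class of targets that includes $G$ and $S^m$ with $m\ge3$. They asked how many geometrically distinct harmonic maps $M\to S^m$ there are.
- Stable stationary harmonic maps into $G$ are smooth outside codimension four. This is due to Krantz [Kr], following Schoen–Uhlenbeck [SU2] and Hsu [Hs].

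### New results

A **Coulomb gauge** for a smooth connection $A$ is a weak solution $g\in H^1(M,G)$ of (1) that is smooth outside a closed set $\Sigma$. We require $\Sigma$ to be empty if $n=3$, finite if $n=4$, and of Hausdorff dimension at most $n-4$ in general. We call $B=A^g$ a **Gribov copy** of $A$. Its Faddeev–Popov form is
$$Q_B(\xi)=\int\langle d_{A_0}\xi,d_B\xi\rangle,\qquad \xi\in C_c^\infty(M\setminus\Sigma,\mathfrak g).$$
Write $\operatorname{ind}B$ for the index of this form and, when $B$ is smooth, $\operatorname{nul}B$ for its nullity. The copies of index zero make up the closed Gribov region. Let $\mathcal N_A(\Lambda)\le\infty$ be the number of copies with $\|B-A_0\|_{L^2}^2\le\Lambda$, counted modulo the stabilizer of $A_0$.

**Theorem A.** *Suppose $A_0$ is fixed by a constant gauge transformation $z$ of prime order. This is automatic if $A_0=0$, and it holds for every $A_0$ if $G$ has nontrivial centre. There are constants $a_1,a_2,a_3>0$, depending only on $M,G,z$, such that the following holds for every smooth connection $A$.*

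*(a) For each integer $k\ge0$ there is a Gribov copy $B_k$ of $A$ with $\operatorname{ind}B_k\le k$ and*
$$a_1k^{2/n}-C\le\|B_k-A_0\|_{L^2}^2\le a_2k^{2/n}+C,$$
*where $C$ is independent of $k$. If $n=3$, then $B_k$ is smooth and $k\le\operatorname{ind}B_k+\operatorname{nul}B_k$.*

*(b) $\mathcal N_A(\Lambda)\ge a_3\Lambda^{n/2}$ for all large $\Lambda$.*

No symmetry or genericity of $A$ or of the metric is assumed. The gauge transformations are not required to be null-homotopic.

Take $A=A_0=0$, and recall that $SU(2)=S^3$ is totally geodesic in $S^m$. This shows that the answer to the question of [KS] is "infinitely many".

**Corollary.** *Every closed Riemannian 3-manifold admits smooth harmonic maps of arbitrarily large energy into $G$, and into $S^m$ for each $m\ge3$. For large $\Lambda$, at least $c\Lambda^{3/2}$ of them, distinct modulo isometries of the target, have energy at most $\Lambda$. For $n\ge4$ the same holds with exponent $n/2$ and singular sets of dimension at most $n-4$.*

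The second theorem shows that the singular sets in Theorem A are necessary. In dimensions four and higher, even the existence half of the gauge-fixing conjecture fails for smooth fields. Let $\mathbb B\subset\mathbb R^n$ be the unit ball.

**Theorem B.** *Let $n\ge4$.*

*(a) There is a smooth connection with compact support in $\mathbb B$, and a $C^2$-neighbourhood $\mathcal U$ of it among smooth connections on $\overline{\mathbb B}$, with these properties.*

- *For $A\in\mathcal U$, there is no smooth $g:\overline{\mathbb B}\to G$ such that $d^*A^g=0$ and the tangential part of $A^g$ vanishes on $\partial\mathbb B$.*
- *For $A\in\mathcal U$ compactly supported in $\mathbb B$, there is no smooth $g:\mathbb R^n\to G$ such that $d^*A^g=0$ and $\liminf_{R\to\infty}R^{2-n}\int_{\mathbb B_R}|A^g|^2=0$.*

*(b) Let $G=SU(N)$. For every closed $M$, every $A_0$ and every $k\ge 0$, there is a nonempty $C^2$-open set of smooth connections that have no smooth Gribov copy of index at most $k$. In particular, their smooth orbits miss the Gribov region.*

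The boundary condition in (a) is the conductor condition of [Gry]. The decay condition holds if $A^g=o(1/|x|)$, or if $A^g\in L^q$ for some $2\le q\le n$. Part (b) shows that the theorem of [DZ] has no smooth counterpart for $n\geq4$.

### Methods and credit

We apply equivariant min-max to a Ginzburg–Landau relaxation of the norm. The cohomological scheme follows the theory of minimal hypersurfaces [Gu, MN, GG]. The compactness argument of Sections 2 and 3 adapts [CS, Li, LW, Hs, KS] to connections and forcing terms.

The main new ingredient is in Section 4. There we construct topologically nontrivial $k$-parameter families of gauge transformations with the optimal energy $O(k^{2/n})$. Section 5 adds a perturbation argument that prevents the min-max values from merging when the relaxation is removed.

Theorem B combines a dipole construction in the spirit of [HL], a Pohozaev identity as in [KW], and the averaging method of [HW].

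## 2. Local estimates

Let $\mathbb V$ be the space of complex $N\times N$ matrices, with $\langle X,Y\rangle=\operatorname{Re}\operatorname{tr}X^*Y$. On $\mathbb V$-valued functions put
$$Du=du+Au-uA_0,\qquad \Delta=-D^*D.$$
This is a metric connection. Its parallel transport has the form $u\mapsto g_1ug_2$ with $g_i\in G$. For $G$-valued $g$,
$$E(g):=\tfrac12\int|Dg|^2=\tfrac12\|A^g-A_0\|_{L^2}^2 .$$
Along $g_t=ge^{t\xi}$ we have $\frac{d}{dt}E(g_t)=\int\langle A^{g_t}-A_0,d_{A_0}\xi\rangle$. Thus (1) is the Euler–Lagrange equation of $E$, and $Q_B$ is its Hessian. In terms of the second fundamental form $\mathrm{II}$ of $G\subset\mathbb V$, with $v=g\xi$, these read
$$\Delta g=\sum_a\mathrm{II}(D_ag,D_ag),\qquad Q_B(\xi)=\int|Dv|^2-\langle\Delta g,\mathrm{II}(v,v)\rangle. \tag{2}$$

Fix a smooth $G\times G$-invariant function $W:\mathbb V\to[0,\infty)$ that equals $\operatorname{dist}(\cdot,G)^2$ near $G$, is positive off $G$, and equals $|u|^2$ for $|u|\ge R_0$, where $R_0\ge1$. For $0<\varepsilon\le1$ set
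$$e=\tfrac12|Du|^2+\varepsilon^{-2}W(u),\qquad E_\varepsilon(u)=\int_Me .$$
We study smooth solutions of
$$\Delta u=\varepsilon^{-2}\nabla W(u)+f,\qquad \|f\|_{C^1}\le1. \tag{3}$$
The maximum principle gives $|u|\le R_0$. Put $\Theta(x,r)=r^{2-n}\int_{\mathbb B_r(x)}e$.

**Lemma 1.** *There are $\eta,r_0,C>0$, depending only on $n,G,W$, a $C^3$ bound for the metric and $C^2$ bounds for $A,A_0$, such that for $r\le r_0$:*

*(i) $\exp(Cr)(\Theta(x,r)+r)$ is nondecreasing in $r$;*

*(ii) if $\Theta(x,r)\le\eta$, then $e\le Cr^{-2}$ on $\mathbb B_{r/4}(x)$.*

*The same holds locally for smooth $G$-valued solutions of (1).*

*Proof.* If $F$ is the curvature of $D$, then
$$\nabla_be-\nabla^a\langle D_au,D_bu\rangle=\langle F_{ba}u,D^au\rangle-\langle f,D_bu\rangle. \tag{4}$$
The right side is $O(|Du|)$. Pair (4) with the radial field $\frac12\nabla\operatorname{dist}(x,\cdot)^2$ and integrate over $\mathbb B_r(x)$. This gives
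$$\partial_r\Theta\ge-C\Theta-Cr^{2-n}\int_{\mathbb B_r(x)}|Du|\ge-C\Theta-Cr^2,$$
which proves (i).

The Bochner formula gives
$$\Delta e\ge\tfrac12\varepsilon^{-4}|\nabla W|^2+2\varepsilon^{-2}W''(Du,Du)-C(e+1).$$
Near $G$ we have $|\nabla W|^2=4W$ and $W''\ge-C\sqrt W$. Away from $G$ we have $\varepsilon^{-2}\le Ce$. In both cases $\bar e=e+1$ satisfies $\Delta\bar e\ge-C\bar e^2$. For $G$-valued solutions the same inequality follows from $\langle D\Delta g,Dg\rangle=-|\Delta g|^2\ge-C|Dg|^4$.

Let $y_0$ maximize $(r/2-\operatorname{dist}(x,y))^2\bar e(y)$ on $\mathbb B_{r/2}(x)$, and put $s=\bar e(y_0)^{-1/2}$. Suppose the maximum is at least $4$. Then $\bar e\le4s^{-2}$ on $\mathbb B_s(y_0)$, so the mean value inequality and (i) give
$$1\le C(\Theta(y_0,s)+s^2)\le C(\eta+r_0).$$
This is impossible for small $\eta$ and $r_0$, and (ii) follows. ∎

Now let $u_j$ solve (3) with $\varepsilon_j\to0$ and $\|f_j\|_{C^1}\to0$. Put
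$$Q_j(v)=\int|Dv|^2+\varepsilon_j^{-2}W''(u_j)(v,v).$$

**Lemma 2.** *Suppose the densities $e_j$ are locally uniformly bounded on an open set $U$. Then a subsequence converges in $C^1_{\rm loc}(U)$ to a smooth $G$-valued solution $g$ of (1), and $e_j\to\frac12|Dg|^2$ locally uniformly. The index of $g$ on $U$ is at most $\liminf\operatorname{ind}Q_j$. If $U=M$, then also*
$$\operatorname{ind}A^g+\operatorname{nul}A^g\ge\limsup(\operatorname{ind}Q_j+\operatorname{nul}Q_j).$$
*The local statements also hold when the metric and connections depend on $j$ and converge smoothly.*

*Proof.* On compact subsets $u_j$ approaches $G$ uniformly, and
$$\Delta W(u_j)\ge4\varepsilon_j^{-2}W-C\sqrt W\ge2\varepsilon_j^{-2}W-C\varepsilon_j^2.$$
On a small ball $\mathbb B_\rho(x)$, compare $W(u_j)$ with the supersolution $C\varepsilon_j^4+\exp\big(c(\operatorname{dist}(x,\cdot)^2-\rho^2)/\varepsilon_j\big)$. This gives $W(u_j)\le C\varepsilon_j^4$ locally.

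Hence $\Delta u_j$ is locally bounded. A subsequence converges in $C^{1,1/2}_{\rm loc}$, and $\Delta u_j\to\Delta g$ weak-$*$ in $L^\infty_{\rm loc}$. The limit $\Delta g$ is normal to $G$, so $g$ solves (2) and is smooth.

Split vectors as $v=v^\top+v^\perp$ at the point of $G$ nearest to $u_j$. Expanding the Hessian of the squared distance gives
$$\varepsilon_j^{-2}W''(u_j)(v,v)=2\varepsilon_j^{-2}|v^\perp|^2-\langle\Delta u_j-f_j,\mathrm{II}(v^\top,v^\top)\rangle+O(\varepsilon_j^2)|v|^2. \tag{5}$$
If $v=g\xi$ has compact support in $U$, then $v^\top\to v$ in $C^1$, so $Q_j(v^\top)\to Q_{A^g}(\xi)$. This proves the index bound.

Finally let $U=M$, and take $L^2$-orthonormal bases of $l$-dimensional spaces on which $Q_j\le0$. By (5) the basis elements are bounded in $H^1$ and their normal parts tend to zero in $L^2$. Their subsequential limits span an $l$-dimensional space of tangent fields on which the form (2) is nonpositive. ∎

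## 3. Compactness

The instability of harmonic cones in $G$ is due to Krantz [Kr]. The next lemma gives a short proof, using the classical potential for the conserved current.

**Lemma 3.** *Let $h:S^2\to G$ be a nonconstant harmonic map, and let $B=h^{-1}dh$. Then $Q_B(\xi)\le-2\int|\xi|^2$ for some $\xi\neq0$. Consequently, nonconstant harmonic maps into $G$ of the following two types have infinite index:*

*(i) maps on $\mathbb R^2\times\mathbb R^{n-2}$ pulled back from finite-energy maps on $\mathbb R^2$;*

*(ii) maps on $(\mathbb R^3\setminus0)\times\mathbb R^{n-3}$ of the form $(y,t)\mapsto h(y/|y|)$.*

*Proof.* Since $d^*B=0$, we can write $B=*d\xi$ with $\int\xi=0$. In conformal coordinates, $B=-\xi_y\,dx+\xi_x\,dy$. Flatness of $B$ says $\xi_{xx}+\xi_{yy}+[\xi_x,\xi_y]=0$. Hence $\int|d\xi|^2=\int\langle\xi,[\xi_x,\xi_y]\rangle\,dx\,dy$, and
$$Q_B(\xi)=\int|d\xi|^2-2\int\langle\xi,[\xi_x,\xi_y]\rangle\,dx\,dy=-\int|d\xi|^2\le-2\int|\xi|^2.$$

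In case (i), the planar map extends harmonically to $S^2$ by the removable singularity theorem [SaU]. The form $Q_B$ is conformally invariant and a point has zero capacity. So there is a negative direction with compact support in $\mathbb R^2$.

In case (ii), the field $\chi(r)\xi$ on $\mathbb R^3\setminus0$ has second variation at most $\|\xi\|_{L^2}^2\int(r^2\chi'^2-2\chi^2)\,dr$. This is negative for some $\chi\in C_c^\infty(0,\infty)$, because the sharp Hardy constant is $1/4$.

In either case, multiply by a slowly varying cutoff in the remaining variables. Translates in case (i), and dilates in case (ii), give infinitely many negative directions with disjoint supports. ∎

**Proposition 4.** *Let $u_j$ solve (3) with $\varepsilon_j\to0$ and $\|f_j\|_{C^1}\to0$. Suppose $E_{\varepsilon_j}(u_j)$ is bounded and $\operatorname{ind}Q_j\le I$. Then a subsequence converges in $L^2$ to a Coulomb gauge $g$ with*
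$$E(g)=\lim E_{\varepsilon_j}(u_j),\qquad\operatorname{ind}A^g\le I.$$
*If $n=3$, the conclusions of Lemma 2 hold with $U=M$.*

*Proof.* **Step 1: blow-ups and cones.** Pass to weak limits of measures
$$e_j\rightharpoonup\mu,\qquad\langle D_au_j,D_bu_j\rangle\rightharpoonup\mathsf m_{ab},\qquad\varepsilon_j^{-2}W(u_j)\rightharpoonup\omega .$$
The matrix measure $\mathsf m$ is nonnegative, and $\mu=\frac12\operatorname{tr}\mathsf m+\omega$. By Lemma 1, $\mu(\mathbb B_r(x))\le Cr^{n-2}$, and the density $\theta(x)=\lim_{r\to0}r^{2-n}\mu(\mathbb B_r(x))$ exists and is upper semicontinuous. The *singular set* $\Sigma=\{\theta>0\}$ equals $\{\theta\ge\eta\}$. Off $\Sigma$, the $e_j$ are locally uniformly bounded.

A *blow-up* is a triple $(\mu,\mathsf m,\omega)$ on $\mathbb R^n$ obtained in the same way from a subsequence of $v_j(y)=u_j(x_j+r_jy)$. Here we use a normal chart, with $x_j\to0$ and $r_j\to0$. The $v_j$ solve equations of type (3) with parameter $\tilde\varepsilon_j=\varepsilon_j/r_j$. Their metrics tend to the Euclidean metric, and their connections and forcing terms tend to zero.

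Blow-ups inherit the properties listed above, and the $v_j$ inherit the index bound on compact sets. By a diagonal argument, tangents of the original triple and tangents of blow-ups are blow-ups.

By (4), every blow-up satisfies $\partial_b\mu=\sum_a\partial_a\mathsf m_{ab}$. So if $\mathsf mv=0$ for a constant vector $v$, then $\mu$ is invariant under translation along $v$. Testing with radial fields gives, for almost all $r<R$,
$$\frac{\mu(\mathbb B_R)}{R^{n-2}}-\frac{\mu(\mathbb B_r)}{r^{n-2}}=\int_{\mathbb B_R\setminus\mathbb B_r}\frac{y^ay^b}{|y|^n}\,d\mathsf m_{ab}+2\int_r^R\frac{\omega(\mathbb B_s)}{s^{n-1}}\,ds. \tag{6}$$

Call a nonzero blow-up a *$d$-cone* if $\omega=0$, $\mathsf my=0$, and $\mathsf mv=0$ for all $v$ in a $d$-dimensional subspace $L$. For a cone, $\operatorname{div}(y\mu)=(n-2)\mu$, so $\mu$ is homogeneous of degree $n-2$. By (6), a tangent at a singular point is a $0$-cone. A tangent of a $d$-cone at a singular point $y\notin L$ is a $(d+1)$-cone, with subspace $L\oplus\mathbb Ry$.

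If a blow-up has $\omega=0$ and $\mu\ne0$, then $\tilde\varepsilon_j\to0$. Otherwise, elliptic estimates and $|\nabla W|^2\le CW$ show that a subsequence of $v_j$ converges in $C^1_{\rm loc}$ to a bounded harmonic function on $\mathbb R^n$. This function is constant, which forces $\mu=0$. So Lemma 2 applies to such blow-ups off their singular sets.

**Step 2: there is no $(n-2)$-cone.** Suppose there is one. By homogeneity and translation invariance, $\mu$ is a positive multiple of Lebesgue measure on $L$. Write points as $(y,t)\in\mathbb R^2\times L$, and set
$$h_j(t)=\int_{|y|<2}\big(|D_Lv_j|^2+\tilde\varepsilon_j^{-2}W(v_j)\big)(y,t)\,dy .$$
Then $h_j\to0$ in $L^1_{\rm loc}$. The weak maximal inequality gives points $t_j$ with $|t_j|\le1$ and
$$\sup_{0<r<1}r^{2-n}\int_{|t-t_j|<r}h_j\to0. \tag{7}$$

Let $q_j(r)=\max_{|y|\le1}r^{2-n}\int_{\mathbb B_r(y,t_j)}e(v_j)$. This function is continuous, $q_j(0+)=0$, and $\liminf_jq_j(r)\ge\eta$ for each fixed $r$. Choose $\lambda_j\to0$ with $q_j(\lambda_j)=\eta/2$. The maximizing points $y_j$ tend to $0$, since $e(v_j)$ is locally bounded off $L$.

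Rescale by $\lambda_j$ about $(y_j,t_j)$. By (7), the resulting blow-up has $\hat\omega=0$ and $\hat{\mathsf m}v=0$ for $v\in L$. Thus $\hat\mu$ is $L$-invariant, and every open unit ball has $\hat\mu$-measure at most $\eta/2$. By monotonicity there are no singular points, and so $\hat\mu(\mathbb B_1)=\eta/2$. Lemma 2 now yields a nonconstant harmonic map of index at most $I$ that is independent of $t$. Its energy on $\mathbb R^2$ is finite because $\hat\mu(\mathbb B_R)\le CR^{n-2}$. This contradicts Lemma 3(i).

**Step 3: there is no $(n-3)$-cone.** By Step 2, such a cone has no singular point off $L$. There the $v_j$ converge to a harmonic map of the form in Lemma 3(ii), with index at most $I$. This map is constant, so $\mu$ is supported on $L$. But $\mu(\mathbb B_r(y))\le Cr^{n-2}$ implies $\mu(L)=0$, a contradiction.

**Step 4: conclusion.** If $n=3$, Step 3 shows that $\Sigma$ is empty.

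If $n=4$ and distinct singular points $x_i$ converge to $x$, rescale about $x$ by $\operatorname{dist}(x_i,x)$. This gives a $0$-cone with a singular point on the unit sphere, and hence a $1$-cone. So $\Sigma$ is finite.

In general we use Federer's dimension reduction, as in [SU1, §5]. If a singular set has positive $\mathcal H^s$-measure, then outside any given $\mathcal H^s$-null set there is a point with a tangent whose singular set again has positive $\mathcal H^s$-measure. This uses only the density theorem for Hausdorff content and the upper semicontinuity of $\theta$ under convergence of measures. For $s>n-4$, choose the point outside $L$ at each stage. Iteration produces an $(n-3)$-cone, which is impossible. Therefore $\dim\Sigma\le n-4$.

It follows that $\mu(\Sigma)=0$. Let $g$ be a weak $H^1$ limit of $u_j$. Lemma 2 on $M\setminus\Sigma$ gives smoothness there, the index bound, and $E(g)=\mu(M)$. Since $\Sigma$ has zero capacity, (1) holds weakly on all of $M$. ∎

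## 4. Families of optimal energy

Let $Z=\langle z\rangle$, of prime order $p$. Identify $Z$ with the group of $p$-th roots of unity, so that it acts on each $\mathbb C^d$. It acts on $\mathbb V$ by right multiplication.

Each group $H^k(BZ;\mathbb F_p)$ is one-dimensional, and there are generators $w_k$ with $w_kw_{2d}=w_{k+2d}$. For a free $Z$-space $X$, we say that *$w_k\ne0$ on $X$* if its pullback to $X/Z$ is nonzero. This property passes from $X$ to $Y$ along any equivariant map $X\to Y$ of free spaces.

**Proposition 5.** *For each $k\geq0$ there is a compact free $Z$-complex $X_k$ on which $w_k\ne0$, and a family $g_\alpha\in H^1(M,G)$, $\alpha\in X_k$, that is continuous in $L^2$ and satisfies*
$$g_{z\alpha}=g_\alpha z,\qquad\int_M|dg_\alpha|^2\le C(M,G,z)\,(k+2)^{2/n}.$$

We transport step functions with $k$ jumps along a Peano curve. We then smooth them at a scale proportional to the distance from the images of the jumps.

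*Proof.* **Step 1: parameters.** Let $EZ$ be the contractible $\Delta$-complex whose simplices are the ordered tuples $[z_0,\dots,z_l]$ of elements of $Z$ [Ha, Example 1B.7]. Let $X_k$ be its $k$-skeleton. Restriction to the $k$-skeleton is injective on $H^k$, so $w_k\ne0$ on $X_k$.

A point $\alpha$ of $[z_0,\dots,z_l]$ with barycentric coordinates $s_0,\dots,s_l$ divides $[0,1]$ into consecutive intervals of lengths $s_i$. Let $T_\alpha$ be the set of their endpoints, and put $\alpha(\zeta)=z_i$ for $\zeta$ in the interior of the $i$-th interval. These definitions respect the face identifications.

The set $T_\alpha$ has at most $k+2$ points and is continuous in $\alpha$ for the Hausdorff distance. For fixed $\zeta$, the value $\alpha(\zeta)$ is locally constant on $\{\alpha:\zeta\notin T_\alpha\}$. Also $T_{z\alpha}=T_\alpha$ and $(z\alpha)(\zeta)=z\,\alpha(\zeta)$.

**Step 2: smoothing.** Let $R=[0,1]^n\times[1,2]$. Choose a smooth $\phi\ge0$, positive on $R$, with compact support in $(-2,2)^n\times(\frac12,4)$. For $q=(\ell,i)\in\mathbb Z\times\mathbb Z^n$ put
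$$\iota_q(x,t)=(2^\ell x-i,\,2^\ell t),\qquad\phi_q=\phi\circ\iota_q,\qquad R_q=\iota_q^{-1}(R),\qquad x_q=2^{-\ell}i.$$
The boxes $R_q$ cover $\mathbb R^n\times(0,\infty)$. On the support of $\phi_q$ we have $|x-x_q|<4\sqrt n\,t$. Distinct indices whose supports meet have distinct residues $[q]\in(\mathbb Z/4)^{1+n}$.

Choose a vector $b_{[q]}\in\mathbb C^2$ for each residue. For any function $\sigma:\mathbb Z^{1+n}\to Z$, define
$$V_\sigma=\sum_q\sigma(q)\,\phi_q\,b_{[q]} .$$
As $\sigma$ and $q$ vary, the maps $V_\sigma\circ\iota_q^{-1}$ near $R$ range over a *finite* list. Indeed, only the levels $\ell-1,\ell,\ell+1$ contribute, with finitely many possible shifts, residues and values of $\sigma$.

At each point of $R$, each map in the list depends linearly and surjectively on the collection $(b_{[q]})$. By the parametric Sard theorem, we can fix this collection so that every map in the list is a submersion at its zeros in $R$.

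For such a map $V$, the zero set has codimension four. Hence $\{|V|\le s\}\cap R$ is covered by $Cs^{3-n}$ balls of radius $s$, for $s\le1$. Its projection to $[0,1]^n$ has measure at most $Cs^3$. Therefore
$$\int_{[0,1]^n}\ \sup_{1\le t\le2}|V(x,t)|^{-2}\,dx\le C. \tag{8}$$

**Step 3: the family on a cube.** Fix a continuous surjection $\gamma:[0,1]\to[-1,2]^n$. Whenever $x_q\in[-1,2]^n$, choose $\zeta_q\in\gamma^{-1}(x_q)$. For $x\in[0,1]^n\setminus\gamma(T_\alpha)$ set
$$t_\alpha(x)=\frac{\operatorname{dist}(x,\gamma(T_\alpha))}{12n},\qquad v_\alpha(x)=\sum_q\alpha(\zeta_q)\,\phi_q(x,t_\alpha(x))\,b_{[q]} .$$
If $(x,t_\alpha(x))\in\operatorname{supp}\phi_q$, then $|x-x_q|<\min\{1,\operatorname{dist}(x,\gamma(T_\alpha))\}$. So $\zeta_q$ is defined and lies outside $T_\alpha$. Thus $v_\alpha$ is well defined, and it equals $V_\sigma(x,t_\alpha(x))$ for some $\sigma$. By Step 1, $v_{z\alpha}=zv_\alpha$, and $v_{\alpha'}(x)\to v_\alpha(x)$ as $\alpha'\to\alpha$.

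Where the graph of $t_\alpha$ lies in a box of level $\ell$, we have $|dv_\alpha|\le C2^\ell$. By (8), this box contributes at most $C2^{(2-n)\ell}$ to $\int|dv_\alpha|^2/|v_\alpha|^2$.

Only levels $\ell\ge0$ occur. A box of level $\ell$ met by the graph lies within $C2^{-\ell}$ of $\gamma(T_\alpha)$. So there are at most $C\min\{2^{n\ell},k+2\}$ such boxes. Since $n\ge3$,
$$\int_{[0,1]^n}\frac{|dv_\alpha|^2}{|v_\alpha|^2}\le C\sum_{\ell\ge0}2^{(2-n)\ell}\min\{2^{n\ell},k+2\}\le C(k+2)^{2/n}. \tag{9}$$

By (8), $v_\alpha\ne0$ almost everywhere. The maps $v_\alpha(|v_\alpha|^2+s^2)^{-1/2}$ are bounded and locally Lipschitz off a finite set, and their energies are bounded by (9). Letting $s\to0$ shows that $\hat v_\alpha=v_\alpha/|v_\alpha|$ lies in $H^1([0,1]^n,S^3)$ and obeys the same bound. By dominated convergence it is $L^2$-continuous in $\alpha$.

**Step 4: passing to $M$ and $G$.** Since $\pi_1(G)=\pi_2(G)=0$, every principal $G$-bundle over the lens space $S^3/Z$ is trivial. Hence there is a smooth map $\tau:S^3\to G$ with $\tau(zv)=\tau(v)z$.

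Triangulate $M$, send its vertices to points of $(0,1)^n$ in general position, and extend affinely. The resulting map $\Psi:M\to(0,1)^n$ is Lipschitz, and is bi-Lipschitz on each simplex. Composition with $\Psi$ is therefore bounded on $L^2$ and on $H^1$. Take $g_\alpha=\tau\circ\hat v_\alpha\circ\Psi$. ∎

## 5. Proof of Theorem A

Let $H=H^1(M,\mathbb V)$. Since $z$ fixes $A_0$, right multiplication by $z$ commutes with $D$ and preserves $E_\varepsilon$. The action is free outside the fixed subspace $H^Z$. For a continuous invariant functional $J$, define
$$c_k(J)=\inf\{b:\ w_k\ne0\text{ on }\{J<b\}\setminus H^Z\}.$$
We use functionals of the form
$$J=E_\varepsilon+t\,\psi\circ\pi,\qquad t\ge0. \tag{10}$$
Here $\pi$ is the $L^2$ projection onto a finite sum $H_0$ of eigenspaces of $D^*D$, and $\psi\in C_c^\infty(H_0,[0,1])$ is invariant.

**Lemma 6.** *Let $J$ be as in (10), and put $b_*=\inf_{H^Z}J$.*

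*(i) If $c_k(J)<b_*$, then $J$ has a smooth critical point at level $c_k(J)$ whose Hessian satisfies $\operatorname{ind}\le k\le\operatorname{ind}+\operatorname{nul}$.*

*(ii) If the family of Proposition 5 satisfies $\sup_\alpha J(g_\alpha)<b_*$, then $c_k(J)\le\sup_\alpha J(g_\alpha)$.*

*Proof.* The functional $J$ is coercive, and it is $C^2$ because $W''$ is bounded and continuous. Split $H=H_-\oplus H_+$, where $H_-\supset H_0$ is a finite sum of eigenspaces of $D^*D$ and all eigenvalues on $H_+$ exceed $2\varepsilon^{-2}\sup|W''|$.

For $y\in H_-$, the function $J(y+\cdot)$ is uniformly convex on $H_+$. Its minimizer $s(y)$ is equivariant, and is $C^1$ by the implicit function theorem. The reduced function $\hat J(y)=J(y+s(y))$ is proper and $C^2$. Its critical points correspond to those of $J$, with the same index and nullity, since its Hessian is a Schur complement.

The projection to $H_-$ and the map $y\mapsto y+s(y)$ are equivariant maps in both directions between sublevel sets of $J$ and $\hat J$. Below the level $b_*$ these sets are free, so $w_k$ is nonzero on one exactly when it is nonzero on the other. The projection is $L^2$-continuous, which proves (ii).

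For (i), approximate $\hat J$ in $C^2$ by Morse functions on a compact sublevel set in the manifold $\{\hat J<b_*\}/Z$. For a Morse function, the level at which $w_k$ becomes nonzero has nonzero relative cohomology in degree $k$. It therefore contains a critical point of index $k$. These levels converge to $c_k(J)$, and a limit of the critical points satisfies the stated inequalities. It is smooth by elliptic regularity. ∎

### Part (a)

Let $Pu=u-\frac1p\sum_{i=0}^{p-1}uz^i$ be the orthogonal projection onto the complement of the fixed subspace of $\mathbb V$. On $G$, the function $|Pu|^2$ is a constant $\kappa>0$. So $|Pu|^2\ge\kappa/2-CW(u)$ on $\mathbb V$. In particular, $\inf_{H^Z}E_\varepsilon\to\infty$ as $\varepsilon\to0$.

The numbers $c_k(E_\varepsilon)$ increase as $\varepsilon$ decreases. Call their limit $c_k$. Since $W(g_\alpha)=0$, Proposition 5 and Lemma 6(ii) give
$$2c_k\le a_2k^{2/n}+C.$$

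For the lower bound, fix $b$. If $\varepsilon$ is small, every $u$ with $E_\varepsilon(u)<b$ satisfies
$$\|Pu\|_{L^2}^2\ge\tfrac14\kappa\operatorname{vol}M,\qquad\|du\|_{L^2}^2\le4b+C,$$
with $C$ independent of $b$. Let $0=\lambda_1<\lambda_2\le\cdots$ be the eigenvalues of the scalar Laplacian, and let $m=\lfloor k/\dim_{\mathbb R}\mathbb V\rfloor$.

Suppose $4b+C<\frac14\kappa\lambda_{m+1}\operatorname{vol}M$. Then the first $m$ Fourier coefficients of $Pu$ cannot all vanish. They define an equivariant map from $\{E_\varepsilon<b\}$ to the unit sphere of $(P\mathbb V)^m$. This sphere is free and has dimension less than $k$, so $w_k=0$ on $\{E_\varepsilon<b\}$. Since $\lambda_{m+1}\ge c\,m^{2/n}$, we obtain
$$2c_k\ge a_1k^{2/n}-C.$$

Now take the critical points of $E_\varepsilon$ given by Lemma 6(i), and let $\varepsilon\to0$. Proposition 4 gives a Coulomb gauge $g_k$ with $E(g_k)=c_k$ and the asserted index bounds. Put $B_k=A^{g_k}$. ∎

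### Part (b)

We may assume $\mathcal N_A(\Lambda)<\infty$. Put $d=\dim G+1$. We claim that
$$c_k<c_{k+2d}\quad\text{whenever}\quad2c_{k+2d}\le\Lambda. \tag{11}$$
Given this, the copies $B_0,B_{2d},B_{4d},\dots$ have distinct norms as long as their squared norms are at most $\Lambda$. The upper bound in (a) then proves (b).

Suppose instead that $c_k=c_{k+2d}=c\le\Lambda/2$. Let $K\subset L^2$ be the set of Coulomb gauges of energy $c$. Two gauges give the same copy exactly when they differ on the left by an element of the stabilizer of $A$. So $K$ is a finite union of orbits of the compact group $\operatorname{Stab}(A)\times\operatorname{Stab}(A_0)$. These orbits are closed manifolds of dimension at most $2d-2$ on which $Z$ acts freely. By obstruction theory there is an equivariant map $K\to S^{2d-1}\subset\mathbb C^d$.

Extend this map by Tietze's theorem and average over $Z$. We get a continuous equivariant map $\Phi:L^2(M,\mathbb V)\to\mathbb C^d$. As $K$ is compact, we can choose $H_0$ so large that $\Phi\ne0$ on $\pi K$. Choose $\psi$ equal to $1$ near $\pi K$ and supported in $\{\Phi\ne0\}$. Let $J_{\varepsilon,t}$ be the functional (10).

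For every $b$,
$$\{E_\varepsilon<b\}\subset\{J_{\varepsilon,t}<b\}\cup\{\Phi\circ\pi\ne0\}.$$
The last set maps equivariantly to $S^{2d-1}$, so $w_{2d}$ vanishes on it. If $w_k$ vanishes on $\{J_{\varepsilon,t}<b\}$, then $w_{k+2d}=w_kw_{2d}$ vanishes on the union of these two open sets. Therefore
$$c_k(E_\varepsilon)\le c_k(J_{\varepsilon,t})\le c_{k+2d}(E_\varepsilon).$$
Thus $c_k(J_{\varepsilon,t})\to c$ as $\varepsilon\to0$, uniformly in $t$.

Let $u_{\varepsilon,t}$ be the critical point of $J_{\varepsilon,t}$ given by Lemma 6(i). It solves (3) with $f=t\nabla\psi(\pi u_{\varepsilon,t})$, so $\|f\|_{C^1}\le Ct$. The Hessian of $E_\varepsilon$ at this point has index at most $k+\dim H_0$.

By Proposition 4, along any sequence $(\varepsilon,t)\to(0,0)$ a subsequence of $u_{\varepsilon,t}$ converges in $L^2$ to a point of $K$. Hence there is $t_0>0$ such that $\psi=1$ near $\pi u_{\varepsilon,t}$ whenever $\varepsilon,t<t_0$. For these parameters, $u_{\varepsilon,t}$ is a critical point of $E_\varepsilon$ itself, and
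$$E_\varepsilon(u_{\varepsilon,t})=c_k(J_{\varepsilon,t})-t.$$

Now fix $t\in(0,t_0)$ and let $\varepsilon\to0$. Proposition 4 gives a Coulomb gauge of energy exactly $c-t$. Since $t$ is arbitrary, $\mathcal N_A(\Lambda)=\infty$. This contradiction proves (11). ∎

## 6. Proof of Theorem B

### The obstruction

Since $\pi_3(G)\ne0$, there is a smooth map $h_1:\mathbb R^3\to G$, equal to $1$ outside the unit ball, that represents a nonzero class. Write $x=(x',x'')\in\mathbb R^3\times\mathbb R^{n-3}$. Let $\chi$ be a smooth function with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. For $0<\delta<1/100$ put
$$h_\delta(x)=h_1(x'/\delta),\qquad A_\delta=\chi\Big(\frac{|x''|-1/2}{\delta}\Big)\,h_\delta^{-1}dh_\delta .$$
This connection is smooth and compactly supported in $\mathbb B$, and $\|A_\delta\|_{L^2}^2\le C\delta$. Its curvature is bounded by $C\delta^{-2}$. The curvature is supported within $2\delta$ of the $(n-4)$-sphere $\Gamma=\{x'=0,\ |x''|=\frac12\}$.

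**Lemma 7.** *There is $\eta_1>0$, independent of $\delta$, and for each $\delta$ a $C^2$-neighbourhood $\mathcal U_\delta$ of $A_\delta$, with the following property. Suppose the metric on $\mathbb B$ is $\eta_1$-close to the Euclidean metric in $C^3$, that $\|A_0\|_{C^2}\le\eta_1$, and that $A\in\mathcal U_\delta$. Then every smooth solution $g:\mathbb B\to G$ of (1) satisfies $\int_{\mathbb B}|A^g-A_0|^2\ge\eta_1$.*

*Proof.* Fix a unit vector $\mathbf e\in\mathbb R^{n-3}$, and consider the 3-sphere
$$S=\{(x',s\mathbf e):|x'|^2+(s-\tfrac12)^2=\tfrac1{16}\}.$$
Let $U$ be its $\frac18$-neighbourhood. Then $U$ lies in $\mathbb B$, at distance at least $\frac18$ from $\Gamma$.

On $U$, define $h=h_\delta$ where $|x''|<\frac12$, and $h=1$ elsewhere. Then $h$ is smooth, $A_\delta=h^{-1}dh$ on $U$, and $h|_S$ represents $\pm[h_1]$. The map $g|_S$ is null-homotopic, because $g$ extends over $\mathbb B$. So $u=hg$ is not null-homotopic on $S$.

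Put $A'=h(A-A_\delta)h^{-1}$, and define $\mathcal U_\delta$ by the condition $\|A'\|_{C^2(U)}<\eta_1$. We have $(A')^u=A^g$. Hence $u$ solves (1) on $U$ with coefficients bounded independently of $\delta$.

Suppose $\int|A^g-A_0|^2<\eta_1$. For small $\eta_1$, Lemma 1 gives a uniform bound for $|du|$ on a fixed connected neighbourhood of $S$. Also $\|du\|_{L^2(U)}^2\le C\eta_1$. By the Arzelà–Ascoli theorem, if $\eta_1$ is small enough, then $u(S)$ lies in a contractible ball of $G$. This is a contradiction. ∎

### Part (a)

Let $\mathcal U$ be the set of $A\in\mathcal U_\delta$ with $\sup|F_A-F_{A_\delta}|<\delta^n$, where $\delta$ will be chosen small. Suppose $B=A^g$ is a solution of either kind. Put
$$\mathcal E=\int_{\mathbb B}|B|^2,\qquad m^2=\max_{x\in\Gamma}\Theta(x,3\delta),$$
where now $e=\frac12|B|^2$. The constants below do not depend on $\delta$ or $g$.

Integrating (4) against the radial field gives
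$$r\int_{\partial\mathbb B_r(x)}\big(\tfrac12|B|^2-|B(\nu)|^2\big)-\frac{n-2}2\int_{\mathbb B_r(x)}|B|^2=O\Big(r\int_{\mathbb B_r(x)}|F_A||B|\Big), \tag{12}$$
where $\nu$ is the unit normal.

For $r\ge\delta$, the part of $\operatorname{supp}F_{A_\delta}$ in $\mathbb B_r(x)$ is covered by $C(r/\delta)^{n-4}$ balls of radius $3\delta$ centred on $\Gamma$. By Cauchy–Schwarz, each contributes at most $C\delta^{n-3}m$ to $\int|F_{A_\delta}||B|$. Hence
$$\int_{\mathbb B_r(x)}|F_A||B|\le C\delta\,r^{n-4}(m+\mathcal E^{1/2}). \tag{13}$$
By (12) and (13), $\partial_r\Theta\ge-C\delta r^{-2}(m+\mathcal E^{1/2})$. So for $\delta\le s\le R$, with $\mathbb B_R(x)$ in the domain,
$$\Theta(x,s)\le\Theta(x,R)+C\frac\delta s\,(m+\mathcal E^{1/2}). \tag{14}$$

Take $x\in\Gamma$, $s=3\delta$ and $R=\frac12$. This gives $m^2\le C\mathcal E+C(m+\mathcal E^{1/2})$, and so $m\le C(1+\mathcal E^{1/2})$.

On the ball, apply (12) and (13) with $x=0$ and $r=1$. The boundary integral is nonpositive by the boundary condition. On $\mathbb R^n$, apply (14) with $x=0$, $s=1$ and $R\to\infty$ along a suitable sequence. In both cases
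$$\mathcal E\le C\delta(1+\mathcal E^{1/2}).$$
Thus $\mathcal E\le C\delta$, which contradicts Lemma 7 for small $\delta$. ∎

### Part (b)

We first prove an energy bound. Suppose $G=SU(N)$, $g$ is a smooth solution of (1), and $Q_{A^g}\ge0$ on fields supported in an open set $U$. We claim that for $\varphi\in C_c^\infty(U)$,
$$\int\varphi^2|Dg|^2\le C\int|d\varphi|^2+\varphi^2\beta^2,\qquad\text{where }\beta=|A|+|A_0|. \tag{15}$$

At the identity, $\mathrm{II}(X,Y)=\frac12(XY+YX)$. An orthonormal basis $\{Y_i\}$ of $\mathfrak{su}(N)$ satisfies $\sum_iY_iXY_i=X/N-(\operatorname{tr}X)1$ for every matrix $X$. Hence, for $X\in\mathfrak{su}(N)$,
$$2\sum_i|\mathrm{II}(X,Y_i)|^2=\frac{N^2-2}N|X|^2,\qquad\sum_i\langle\mathrm{II}(X,X),\mathrm{II}(Y_i,Y_i)\rangle=\frac{N^2-1}N|X|^2. \tag{16}$$

Let $\mathrm{pr}_g$ be the orthogonal projection onto $T_gG$. Insert $v=\varphi\,\mathrm{pr}_gV$ in (2), and sum over an orthonormal basis of constant matrices $V\in\mathbb V$. The cross terms containing $d\varphi$ cancel, because $\sum_V|\mathrm{pr}_gV|^2=N^2-1$ is constant.

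We have $D(\mathrm{pr}_gV)=(D\,\mathrm{pr}_g)V+O(\beta)$. The squared Hilbert–Schmidt norm of $D_a\mathrm{pr}_g$ is the first expression in (16), with $X=g^{-1}D_ag$. The term containing $\Delta g$ sums to the second expression. Therefore
$$0\le\int(N^2-1)|d\varphi|^2-\frac1N\varphi^2|Dg|^2+C\varphi^2(\beta|Dg|+\beta^2),$$
which implies (15).

Now fix $k+1$ disjoint coordinate balls $U_0,\dots,U_k$ in $M$, so small that the metric on each is $\eta_1/2$-close to Euclidean in $C^0$. Let $U_i'$ be the concentric ball of half the radius. For small $r$, place at least $cr^{-n}$ disjoint coordinate balls of radius $r$ in each $U_i'$. When one of these is rescaled to $\mathbb B$, the metric and $A_0$ satisfy the hypotheses of Lemma 7.

Let $A_*$ equal the rescaled $A_\delta$ on each small ball, and zero elsewhere. Then $\|A_*\|_{L^2}^2\le C\delta r^{-2}$. Choose $\delta=\delta(r)$ so that this is less than $1$. Consider the $C^2$-open set of connections $A$ with $\|A\|_{L^2}<1$ whose rescaled restriction to each small ball lies in $\mathcal U_\delta$. It contains $A_*$.

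Suppose such an $A$ has a smooth copy $A^g$ of index at most $k$. Then $Q_{A^g}\ge0$ on at least one $U_i$. By (15), $\int_{U_i'}|Dg|^2\le C$, with $C$ independent of $r$. So on one of the small balls, $\int|Dg|^2\le Cr^n$. After rescaling to $\mathbb B$, this integral is at most $Cr^2$. For small $r$ this contradicts Lemma 7. ∎

**Remark.** Theorem A does not extend to conductor boundary conditions. By (12), for every $n\ge3$ the zero connection on $\mathbb B$ is its own only smooth copy under these conditions. Yet for $n=3$ the Coulomb holonomy at this connection is dense [Gry]. Dense holonomy therefore does not by itself produce Gribov copies.
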